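\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\RCD}{\mathrm{RCD}}

\title[Covering numbers under positive intermediate curvature]{Sharp covering bounds and Urysohn width under positive intermediate curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
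We prove that in a complete $n$-manifold with $\Ric\ge0$ and $\Scal\ge1$, every ball of radius $R\ge1$ is covered by $C(n)R^{n-2}$ unit balls. This strengthens the recently proved volume bound $\Vol B_R\le C(n)R^{n-2}$. It also proves Gromov's Urysohn width conjecture under nonnegative Ricci curvature, with no noncollapsing assumption. Under positive $(m+1)$-intermediate curvature we strengthen the known volume bound for all $n$ and $m$, and we determine the optimal covering exponent. The covering bound $CR^m$ holds if and only if $(m-1)(n-1)<(m+1)^2$.
\end{abstract}
\maketitle

\section{Introduction}

For an orthonormal basis $e_1,\dots,e_n$, the intermediate curvature of Brendle--Hirsch--Johne \cite{BHJ} is
$\mathcal C_{m+1}=\sum_{a\le m+1}\sum_{b>a}\operatorname{Sect}(e_a\wedge e_b)$.
In particular $\mathcal C_{n-1}=\Scal/2$. We consider complete connected manifolds $M^n$ with
\begin{equation}\label{hyp}
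 \Ric\ge-\delta^2,\qquad \mathcal C_{m+1}\ge1,\qquad 1\le m\le n-2,\quad\delta\ge0 .
\end{equation}
The case $m=0$ is settled by the Bonnet--Myers theorem.

\subsection*{Previous results}
Antonelli \cite[Theorem 1.2]{Ant} proved that $\Vol B_R(p)\le CR^m$ when $\delta R$ is small. Koirala \cite{Koi} independently proved the all-scale bound
\begin{equation}\label{known}
 \Vol B_R(p)\le Ce^{C\delta R}R^m .
\end{equation}
The case $m=n-2$, $\delta=0$ was conjectured by Gromov \cite{Gro}, and was also proved by Ge \cite{Ge} and Kong--Zhu \cite{KZ}. Later Qin \cite{Qin} allowed decaying scalar curvature, and J.~Zhu \cite{Zhu} found the sharp constant for $m=1$, $\delta=0$ and $M$ noncompact.

Let $\Cov(p,R)$ be the least number of unit balls that cover $B_R(p)$. Volume bounds do not control this number, because unit balls may have arbitrarily small volume. Bishop--Gromov comparison gives only the exponent $n$. If $\Vol B_1(x)\ge v_0>0$ for all $x$, then \eqref{known} does bound $\Cov(p,R)$. In this way Antonelli \cite[Theorem 1.4]{Ant} obtained $\UW_m(M)\le C(n,m,v_0)$ for small $\delta$. Here the Urysohn width $\UW_m$ is the infimum, over continuous maps to $m$-dimensional simplicial complexes, of the supremum of the diameters of the fibres.

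Gromov \cite{Gro} conjectured that $\Scal\ge1$ implies $\UW_{n-2}\le C(n)$. This is known for $n=3$ \cite{LM,LW}. For $n\ge4$, Antonelli records that it is unknown whether $v_0$ can be removed from his theorem, even when $\Ric\ge0$.

\subsection*{New results}
Our first theorem improves \eqref{known} for every $n$ and $m$.

\begin{mainthm}\label{A}
Let $0<q\le1$ satisfy $(n-m)\,q\,\bigl((m-1)q+4\bigr)<4n$; for example, $q=(n-m)^{-1/2}$. There is $C=C(n,m,q)$ such that \eqref{hyp} implies, for all $p\in M$ and $R\ge1$,
\[
 \Vol B_R(p)\le Ce^{C\delta R}R^m
 \left(\frac1{\Vol B_R(p)}\int_{B_R(p)}\bigl(\Vol B_1(x)\bigr)^{-q}\,dx\right)^{-1/q}.
\]
\end{mainthm}

The last factor is at most $Ce^{C\delta}$, which recovers \eqref{known}, and it is small when $M$ is collapsed. For $q=1$ the inequality is a covering bound. Put
\[
 D(n,m)=\tfrac12\Bigl(m-1+\sqrt{(m-1)(n-1)}\Bigr).
\]

\begin{mainthm}\label{B}
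\textup{(i)} If $s\ge m$ and $s>D(n,m)$, there is $C=C(n,m,s)$ such that \eqref{hyp} implies $\Cov(p,R)\le Ce^{C\delta R}R^s$ for all $p$ and all $R\ge1$. In particular,
\[
 \Cov(p,R)\le Ce^{C\delta R}R^m\qquad\text{if }(m-1)(n-1)<(m+1)^2 .
\]
This includes scalar curvature in every dimension, all cases with $n-m\le4$, and all cases with $n\le8$.

\textup{(ii)} The range of $s$ is optimal. If $D=D(n,m)\ge m$, there are $c>0$, metrics on $S^n$ with $\Ric\ge0$ and $\mathcal C_{m+1}\ge1$, and radii $R\to\infty$, such that $\Cov(p,R)\ge cR^{D}$ when $D>m$, and $\Cov(p,R)\ge cR^m\log R$ when $D=m$.
\end{mainthm}

The product $S^{n-m}\times\R^m$ shows that $s\ge m$ is always necessary.

\begin{mainthm}\label{C}
Suppose $(m-1)(n-1)<(m+3)^2$, which holds whenever $n-m\le8$ or $n\le16$. There are $\delta(n),C(n)>0$ such that \eqref{hyp} with $\delta\le\delta(n)$ implies $\UW_m(M)\le C(n)$. In particular, in every dimension $n\ge3$,
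\[
 \Ric\ge0,\quad\Scal\ge1\qquad\Longrightarrow\qquad \UW_{n-2}(M)\le C(n).
\]
\end{mainthm}

The same proof bounds the dimension of collapsed limit spaces. Pan--Wei \cite{PW} showed that their Hausdorff dimension can exceed their essential dimension.

\begin{mainthm}\label{D}
An $\RCD(K,N)$ space of essential dimension $k$, with $1\le k<N<\infty$, has Hausdorff dimension at most $\max\{k,D(N,k)\}$. If $D(N,k)<k$, its $k$-dimensional Hausdorff measure is locally finite.
\end{mainthm}

Our constants come from compactness arguments and are not effective. We do not know whether Theorem~\ref{C} holds for the remaining pairs $(n,m)$.

\subsection*{Method and credits}
Intermediate curvature enters only through Antonelli's Hodge obstruction, which shows that large-scale limits have essential dimension at most $m$. The difficulty is that their singular sets have measure zero but may need many balls to cover.

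In Section~\ref{sec:density} we prove a Riccati inequality along geodesics for the density $\theta$ of the limit measure. It limits how fast $\theta$ can vanish near the cut locus. In Section~\ref{sec:conc} we show that a failure of the theorems would produce a nonzero measure on a limit space. The Riccati inequality excludes its singular part, and a stopping-time argument excludes the rest.

The link between $\theta$ and $\Delta-\tr\Hess$ appears, under additional hypotheses, in \cite{BGHZ}. The passage to rays follows the localization method of Cavalletti--Mondino. Lemma~\ref{allard} is a form of Allard's strong constancy lemma \cite{All}. The stopping-time covering resembles those of \cite{KW,Ant}. The examples are adapted from the Grushin constructions of Pan--Wei \cite{PW} and Pan \cite{Pan}.

\section{Tools}

All spaces $(X,d,\mu)$ are $\RCD(K,N)$ with full support and $1<N<\infty$. Balls are open, and we use Bishop--Gromov comparison freely. A pointed space is \emph{normalized} if the unit ball at its base point has measure one. We give $\R^k$ its normalized Lebesgue measure $\mathcal L$, and write
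\[
X_{x,t}=\bigl(X,\ d/t,\ \mu/\mu(B_t(x)),\ x\bigr).
\]
Convergence means pointed measured Gromov--Hausdorff convergence. A sequence of normalized $\RCD(-\varepsilon_i,N)$ spaces with $\varepsilon_i\to0$ subconverges to an $\RCD(0,N)$ space \cite{GMS}, and measures of balls converge. We use the following known results.

\smallskip\noindent
\textbf{(F1) Essential dimension} \cite{MN,BS,AHT,Kit}. There is an integer $k=\dim X\le N$ such that, for $\mu$-a.e.\ $x$, we have $X_{x,t}\to\R^k$ as $t\to0$ and
\[
 \theta(x):=\lim_{t\to0}t^{-k}\mu(B_t(x))\in(0,\infty).
\]
We call such points regular, and set $\theta=1$ elsewhere. We have $k=0$ only if $X$ is a point. The essential dimension $\dim$ is lower semicontinuous under convergence.

\smallskip\noindent
\textbf{(F2) Splitting maps} \cite[\S4]{AH}, \cite[Lemma 1.21]{ABS}. Let normalized $\RCD(-\varepsilon_i,N)$ spaces $(X_i,p_i)$, $\varepsilon_i\to0$, converge to $X$. Write $G(u)=(\langle\nabla u^a,\nabla u^b\rangle)_{a,b}$. Up to a subsequence the following hold.
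\begin{enumerate}
\item[(i)] If $X=\R^k$, there are uniformly Lipschitz harmonic maps $u_i:B_{10}(p_i)\to\R^k$ which converge uniformly to the identity and satisfy $\int_{B_{10}(p_i)}|G(u_i)-I|\,d\mu_i\to0$.
\item[(ii)] Let $u_i:B_{L_i}(p_i)\to\R^k$ be uniformly Lipschitz and harmonic, with $L_i\to\infty$ and $u_i(p_i)=0$. If $\int_{B_L(p_i)}|G(u_i)-I|\,d\mu_i\to0$ for every $L$, then $X=\R^k\times Y$ and $u_i$ converges locally uniformly to the projection. If also $\dim X\le k$, then $Y$ is a point.
\end{enumerate}

In (F3)--(F6), $X$ is $\RCD(0,N)$ and $1\le k=\dim X<N$.

\smallskip\noindent
\textbf{(F3) Polar coordinates} \cite{CM,CMi}. Fix $o\in X$. Almost every $y$ is joined to $o$ by a unique minimizing geodesic $\gamma_{oy}:[0,1]\to X$. For $g\ge0$ and $0<t\le1$,
\begin{equation}\label{mcp}
 \int g(\gamma_{oy}(t))\,d\mu(y)\le t^{-N}\int g\,d\mu .
\end{equation}
Up to a null set, $X$ is a disjoint union of maximal unit-speed minimizing geodesics $\gamma_\alpha:(0,L_\alpha)\to X$ issuing from $o$, called rays. For some probability measure $\mathfrak q$,
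\[
 \mu=\int(\gamma_\alpha)_\#(h_\alpha\,dr)\,d\mathfrak q(\alpha),
\]
where $h_\alpha^{1/(N-1)}$ is positive and concave on $(0,L_\alpha)$. Concavity gives, for finite $L\le L_\alpha$ and $0<r<L$,
\begin{equation}\label{concave}
 -\frac{N-1}{L-r}\le(\log h_\alpha)'(r)\le\frac{N-1}r,
 \qquad L\sup_{(0,L)}h_\alpha\le N\int_0^Lh_\alpha .
\end{equation}

\smallskip\noindent
\textbf{(F4) Second-order calculus} \cite{Gig,GP,Han}. Let $\mathcal D$ be the algebra of compactly supported Lipschitz functions with Laplacian in $L^2$. It contains cutoff functions for all compact sets. Each $\varphi\in\mathcal D$ lies in $H^{2,2}$, with $\|\Hess\varphi\|_2\le\|\Delta\varphi\|_2$, and the usual chain rules hold. Finite sums $\sum a_j\,dw_j\otimes dw_j$, with $a_j$ bounded and Lipschitz and $w_j\in\mathcal D$, are dense among symmetric $L^2$ tensors. The tangent module has dimension $k$. Put
\[
 Z\varphi=\Delta\varphi-\tr\Hess\varphi .
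\]
Han's Bochner inequality gives, for local test functions,
\begin{equation}\label{han}
 \boldsymbol\Gamma_2(\varphi)\ge\Bigl(\frac{(\tr\Hess\varphi)^2}{k}+\frac{(Z\varphi)^2}{N-k}\Bigr)\mu .
\end{equation}

\smallskip\noindent
\textbf{(F5) Differentiation along geodesics} \cite[Theorems 1.1 and 1.2]{GT}. Let $\varphi\in\mathcal D$, and let $\Pi$ be an optimal geodesic plan with uniformly bounded densities and supports. Then $t\mapsto\varphi(\gamma(t))$ is $C^2$ on $[0,1]$ with values in $L^2(\Pi)$. Its derivatives are $\langle\nabla\varphi,\gamma'\rangle$ and $\Hess\varphi(\gamma',\gamma')$, where $\gamma'$ is given by the gradient of a Kantorovich potential.

By \eqref{mcp}, this applies to $\gamma_{xy}|_{[1/4,1]}$ with $x$ fixed, and to $\gamma_{xy}|_{[0,3/4]}$ with $y$ fixed. Write $d_x=d(x,\cdot)$ and
\[
 J_\varphi(x,y)=\tfrac12\langle\nabla d_y^2,\nabla\varphi\rangle(x)+\tfrac12\langle\nabla d_x^2,\nabla\varphi\rangle(y).
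\]
For a.e.\ $(x,y)$ this equals $(\varphi\circ\gamma_{xy})'(1)-(\varphi\circ\gamma_{xy})'(0)$. Hence
\begin{equation}\label{second}
 |J_\varphi(x,y)|\le d(x,y)^2\int_0^1|\Hess\varphi|(\gamma_{xy}(t))\,dt\qquad\text{for a.e. }(x,y).
\end{equation}

\smallskip\noindent
\textbf{(F6) Entropic interpolation} \cite[\S\S1, 4, 5]{GT}. Let $(\varrho_t\mu)_{t\in[0,1]}$ be a $W_2$-geodesic with uniformly bounded densities and supports, and let $P_t$ be the heat semigroup. For $0<\varepsilon<1$ there are nonnegative $g_0^\varepsilon,g_1^\varepsilon\in L^1\cap L^\infty$ such that
\[
 \varrho^\varepsilon_t=P_{\varepsilon t/2}g^\varepsilon_0\cdot P_{\varepsilon(1-t)/2}g^\varepsilon_1,
 \qquad
 \vartheta^\varepsilon_t=\frac\varepsilon2\log\frac{P_{\varepsilon(1-t)/2}g^\varepsilon_1}{P_{\varepsilon t/2}g^\varepsilon_0}
\]
have the following properties. The $\varrho^\varepsilon_t$ are uniformly bounded probability densities with endpoints $\varrho_0,\varrho_1$. For each $t$ they converge to $\varrho_t$ as $\varepsilon\to0$, both in $W_2$ and weakly$^*$ in $L^\infty$. For $0<t<1$, the functions $\vartheta^\varepsilon_t$ and $\log\varrho_t^\varepsilon$ are local test functions, and
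$\partial_t\varrho^\varepsilon_t+\dv(\varrho^\varepsilon_t\nabla\vartheta^\varepsilon_t)=0$.
The energy $\int|\nabla\vartheta^\varepsilon_t|^2\varrho^\varepsilon_t\,d\mu$ is locally integrable in $t$. The entropy $H_\varepsilon(t)=\int\varrho^\varepsilon_t\log\varrho^\varepsilon_t\,d\mu$ lies in $C([0,1])\cap C^2((0,1))$, and
\begin{equation}\label{entropic}
 H_\varepsilon'=\int\langle\nabla\varrho^\varepsilon_t,\nabla\vartheta^\varepsilon_t\rangle\,d\mu,
 \qquad
 H_\varepsilon''=\int\varrho^\varepsilon_t\,d\Bigl(\boldsymbol\Gamma_2(\vartheta^\varepsilon_t)+\frac{\varepsilon^2}4\boldsymbol\Gamma_2(\log\varrho^\varepsilon_t)\Bigr).
\end{equation}

\subsection*{Exponents}
Fix an integer $1\le m<N$. For $0<q\le1$, $\lambda>0$ and $1\le k\le m$, put
\[
 b_k=\frac{(k-1)(1-\lambda)^2+(N-k)(1-q-\lambda)^2}{4\lambda}.
\]
Call $(q,\kappa)$ \emph{admissible} if $\kappa\ge qm$ and $\kappa-qm-b_m>-1$ for some $\lambda>0$. Direct minimization gives
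\[
 2\inf_{\lambda>0} b_m=\sqrt{(N-1)\bigl(m-1+(N-m)(1-q)^2\bigr)}-(m-1)-(N-m)(1-q).
\]
Consequently,
\begin{equation}\label{adm}
\begin{aligned}
 (q,qm)\text{ is admissible}&\iff (N-m)q\bigl((m-1)q+4\bigr)<4N,\\
 (1,s)\text{ is admissible}&\iff s\ge m\text{ and }s>D(N,m).
\end{aligned}
\end{equation}
Until Section~\ref{sec:proofs}, fix an admissible pair and a corresponding $\lambda$. Since
$b_k-b_m=(m-k)q(q-2+2\lambda)/(4\lambda)\le(m-k)q/2$, we have
\begin{equation}\label{allk}
 \kappa-qk\ge0,\qquad \kappa-qk-b_k>-1\qquad(1\le k\le m).
\end{equation}
On any space define
\[
 \zeta(x,r)=\mu(B_r(x))^{1-q}\,r^\kappa .
\]
This function is doubling at bounded scales. On the rescaled space $X_{p,t}$ it becomes $\zeta(x,tr)/\zeta(p,t)$.

\section{The density along geodesics}\label{sec:density}

In this section $X$ is $\RCD(0,N)$, $1\le k=\dim X\le m$, and $f=\log\theta$. On a smooth weighted manifold, $Z\varphi=\langle\nabla f,\nabla\varphi\rangle$. We first prove a weak form of this identity.

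Let $\xi(s)=(1-s)_+^2$ and $V_\sigma(x)=\int\xi(d(x,y)^2/\sigma^2)\,d\mu(y)$. Then $V_\sigma(x)$ is comparable to $\mu(B_\sigma(x))$. For a suitable constant $c_k$, the locally Lipschitz functions $f_\sigma=\log(c_k\sigma^{-k}V_\sigma)$ converge to $f$ a.e.\ as $\sigma\to0$.

\begin{lemma}\label{drift}
For $\varphi\in\mathcal D$ we have $\|\langle\nabla f_\sigma,\nabla\varphi\rangle\|_2\le C(N)\|\Delta\varphi\|_2$, and $\langle\nabla f_\sigma,\nabla\varphi\rangle\to Z\varphi$ in $L^2$ as $\sigma\to0$.
\end{lemma}

\begin{proof}
Write $K=\xi(d(x,y)^2/\sigma^2)$. Differentiate $V_\sigma$ under the integral and add the identity $\int(\langle\nabla_yK,\nabla\varphi\rangle+K\Delta\varphi)\,d\mu(y)=0$. This gives
$\langle\nabla f_\sigma,\nabla\varphi\rangle=A_\sigma\Delta\varphi+T_\sigma\varphi$, where
\[
 A_\sigma g(x)=\frac1{V_\sigma(x)}\int Kg\,d\mu(y),\qquad
 T_\sigma\varphi(x)=\frac2{\sigma^2V_\sigma(x)}\int\xi'\Bigl(\frac{d(x,y)^2}{\sigma^2}\Bigr)J_\varphi(x,y)\,d\mu(y).
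\]
By doubling, the operators $A_\sigma$ are uniformly bounded on $L^2$ and converge strongly to the identity. By \eqref{second}, $|T_\sigma\varphi|\le CS_\sigma|\Hess\varphi|$, where
\[
 S_\sigma g(x)=\frac1{\mu(B_\sigma(x))}\int_{B_\sigma(x)}\int_0^1g(\gamma_{xy}(t))\,dt\,d\mu(y).
\]
The operators $S_\sigma$ are also uniformly bounded on $L^2$. Indeed, by Jensen's inequality it suffices to bound them on $L^1$. For $t\ge\frac12$, apply \eqref{mcp} with $x$ fixed. For $t\le\frac12$, replace $\mu(B_\sigma(x))$ by the comparable $\mu(B_\sigma(y))$ and apply \eqref{mcp} with $y$ fixed. In both cases what remains is the integral of the $\sigma$-ball averages of $|g|$, which is at most $C\|g\|_1$. This proves the first assertion.

Now put
\[
 E_\sigma\varphi=\langle\nabla f_\sigma,\nabla\varphi\rangle-Z\varphi=(A_\sigma-1)\Delta\varphi+T_\sigma\varphi+\tr\Hess\varphi .
\]
Take finitely many $\varphi_j\in\mathcal D$ and bounded Lipschitz functions $a_j$. Off one null set, \eqref{second} holds for all constant linear combinations of the $\varphi_j$. Using the coefficients $a_j(x)$, we obtain
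\[
 \Bigl|\sum a_jT_\sigma\varphi_j\Bigr|\le CS_\sigma\Bigl|\sum a_j\Hess\varphi_j\Bigr|+C\sigma\sum\operatorname{Lip}(a_j)\,S_\sigma|\Hess\varphi_j| .
\]
Therefore
\begin{equation}\label{module}
 \limsup_{\sigma\to0}\Bigl\|\sum a_jE_\sigma\varphi_j\Bigr\|_2\le C(N)\Bigl\|\sum a_j\Hess\varphi_j\Bigr\|_2 .
\end{equation}
For $w\in\mathcal D$, the chain rules give
\[
E_\sigma(w^2/2)-wE_\sigma w=0,\qquad \Hess(w^2/2)-w\Hess w=dw\otimes dw .
\]
Apply \eqref{module} to the functions $\varphi,\ w_j^2/2,\ w_j$ with coefficients $1,\ -a_j,\ a_jw_j$. The result is
\[
 \limsup_{\sigma\to0}\|E_\sigma\varphi\|_2\le C(N)\Bigl\|\Hess\varphi-\sum a_j\,dw_j\otimes dw_j\Bigr\|_2 .
\]
By (F4), the right side can be made arbitrarily small.
\end{proof}

\begin{lemma}\label{entropy}
Let $(\varrho_t\mu)_{t\in[0,1]}$ be a $W_2$-geodesic with uniformly bounded densities and supports. Let $\chi\in C^1(\R)$ be bounded, with $|\chi'|\le1$. Put $H(t)=\int\varrho_t\log\varrho_t\,d\mu$ and $F(t)=\int\chi(f)\varrho_t\,d\mu$. Then, in distributions on $(0,1)$,
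\begin{equation}\label{linear}
 H''\ge-2A(H'+F')-kA^2+2BF'-(N-k)B^2
\end{equation}
holds for $A=0$ and all $B\in\R$. If $\chi'(f)=1$ holds $\varrho_t\mu$-a.e.\ for every $t$, then \eqref{linear} holds for all $A,B\in\R$.
\end{lemma}

\begin{proof}
Let $\iota=1$ if the additional hypothesis holds, and $\iota=0$ otherwise. Take the entropic interpolation of (F6). By \eqref{han} and \eqref{entropic},
\begin{equation}\label{Hpp}
 H_\varepsilon''\ge\int\Bigl(\frac{(\tr\Hess\vartheta^\varepsilon_t)^2}k+\frac{(Z\vartheta^\varepsilon_t)^2}{N-k}\Bigr)\varrho^\varepsilon_t\,d\mu .
\end{equation}
In particular $\Delta\vartheta^\varepsilon_t\in L^2(\varrho^\varepsilon_t\mu)$. Integration by parts with cutoffs then gives $H_\varepsilon'=-\int\Delta\vartheta^\varepsilon_t\,\varrho^\varepsilon_t\,d\mu$ for a.e.\ $t$.

Let $F_\varepsilon(t)=\int\chi(f)\varrho^\varepsilon_t\,d\mu$. Test the continuity equation with $\eta\chi(f_\sigma)$, where $\eta$ is a Lipschitz cutoff, and let $\sigma\to0$. Lemma~\ref{drift} applies to a cutoff of $\vartheta_t^\varepsilon$. For fixed $\varepsilon$, the Laplacian of this function is bounded in $L^2$ locally uniformly in $t\in(0,1)$, by its explicit formula. So dominated convergence applies in $t$. Then let $\eta\to1$. We find that $F_\varepsilon$ is locally absolutely continuous, with
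\[
 F_\varepsilon'=\int\chi'(f)\,Z\vartheta^\varepsilon_t\,\varrho^\varepsilon_t\,d\mu,\qquad
 H_\varepsilon'+F_\varepsilon'=\int\bigl(-\tr\Hess\vartheta^\varepsilon_t+(\chi'(f)-1)Z\vartheta^\varepsilon_t\bigr)\varrho^\varepsilon_t\,d\mu .
\]
Put $\beta_\varepsilon(t)^2=N\int(\chi'(f)-1)^2\varrho^\varepsilon_t\,d\mu$. The Cauchy--Schwarz inequality and \eqref{Hpp} give
\begin{equation}\label{epsineq}
 \iota\,\frac{(H_\varepsilon'+F_\varepsilon')^2}k+\frac{(F_\varepsilon')^2}{N-k}\le(1+\iota\beta_\varepsilon)^2H_\varepsilon'' .
\end{equation}

By tightness and weak$^*$ convergence, $\varrho_t^\varepsilon\to\varrho_t$ against every bounded Borel function. Hence $F_\varepsilon\to F$ and $\iota\beta_\varepsilon\to0$, pointwise and boundedly. The functions $H_\varepsilon$ are convex and have the same endpoint values as the convex function $H$. Also $\liminf H_\varepsilon\ge H$, by lower semicontinuity of the entropy. So a subsequence converges on $(0,1)$ to a convex function $H_*$ lying between $H$ and its chord. In particular,
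\[
 \inf_{0<t<1}\frac{H(t)-H(0)}t\le H_*'\le\sup_{0<t<1}\frac{H(1)-H(t)}{1-t}.
\]
We have $\int_0^1\min(t,1-t)H_\varepsilon''\,dt=H(0)+H(1)-2H_\varepsilon(\frac12)$. Thus \eqref{epsineq} bounds $F_\varepsilon$ in $H^1_{\rm loc}(0,1)$, and $F\in H^1_{\rm loc}(0,1)$. Weak lower semicontinuity gives
\[
 \int_0^1\min(t,1-t)\Bigl(\iota\,\frac{(H_*'+F')^2}k+\frac{(F')^2}{N-k}\Bigr)dt\le H(0)+H(1)-2H(\tfrac12).
\]

Let $t$ be an $L^2$-Lebesgue point of $F'$ at which $H$ is twice differentiable. Apply the last inequality to the restriction of the geodesic to $[t-\tau,t+\tau]$, and divide by $\tau^2$. The corresponding $H_*'$ lies between the extreme slopes of $H$ on that interval, so it tends uniformly to $H'(t)$ as $\tau\to0$. Therefore
\[
 H''\ge\iota\,\frac{(H'+F')^2}k+\frac{(F')^2}{N-k}\qquad\text{a.e.}
\]
The singular part of $H''$ is nonnegative, so \eqref{linear} follows by completing squares.
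\end{proof}

\begin{proposition}[Riccati inequality]\label{riccati}
Fix $o\in X$. For $\mathfrak q$-a.e.\ $\alpha$, the function $f\circ\gamma_\alpha$ agrees a.e.\ with some $f_\alpha\in H^1_{\rm loc}(0,L_\alpha)$. Moreover, the concave function $u_\alpha=\log h_\alpha$ satisfies, for a.e.\ $r$ and all $A,B\in\R$,
\begin{equation}\label{ric}
 u_\alpha''+2A(u_\alpha'-f_\alpha')+2Bf_\alpha'\le(k-1)A^2+(N-k)B^2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix rationals $0<r_1<r_2$ and an integer $j$. Let $Q$ be any set of rays with $\mathfrak q(Q)>0$ on which $L_\alpha>r_2$ and $|u_\alpha|\le j$ on $[r_1,r_2]$. Let $\ell$ be a positive affine function on a compact interval $I\subset(r_1,r_2)$. For small $\sigma>0$ and $t\in I$, put $I_t=[t,t+\sigma\ell(t)]$.

Let $\varrho_t\mu$ be the average over $\alpha\in Q$ of the uniform probability measures on $\gamma_\alpha(I_t)$. This curve is a $W_2$-geodesic. Indeed, $d_o$ is $1$-Lipschitz and sends it to a $W_2$-geodesic in $\R$, while the monotone coupling along rays has the same cost as in $\R$. Its density is $(\mathfrak q(Q)\sigma\ell(t)h_\alpha)^{-1}$ on $\gamma_\alpha(I_t)$, which is bounded.

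Let $\bar u$ and $\bar g$ be the averages over $Q$ of $u_\alpha$ and $g_\alpha=\chi(f\circ\gamma_\alpha)$. Up to an additive constant, $H(t)$ is $-\log\ell(t)$ minus the mean of $\bar u$ on $I_t$. Likewise $F(t)$ is the mean of $\bar g$ on $I_t$. Lemma~\ref{entropy} is invariant under affine changes of time. Letting $\sigma\to0$ in \eqref{linear} gives, in distributions on the interior of $I$,
\begin{equation}\label{avg}
 (\ell'/\ell)^2-\bar u''\ge2A\bigl(\ell'/\ell+\bar u'-\bar g'\bigr)-kA^2+2B\bar g'-(N-k)B^2 .
\end{equation}
This inequality is affine in $(\bar u,\bar g)$, and $Q$ is arbitrary. Using countably many test functions, we see that it holds for $(u_\alpha,g_\alpha)$ for a.e.\ $\alpha$, simultaneously for countably many choices of $\chi,A,B,\ell,I$.

First take $A=0$ and $\ell=1$. Then $-u_\alpha''\ge2Bg_\alpha'-(N-k)B^2$ for all rational $B$. Hence $g_\alpha'$ is a measure without singular part, and $(g_\alpha')^2\le-(N-k)u_\alpha''$ a.e. This bound does not depend on $\chi$. Let $\chi$ run through truncations equal to the identity on larger and larger intervals. Since $f\circ\gamma_\alpha$ is finite a.e., we obtain $f_\alpha\in H^1_{\rm loc}$.

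In particular $f_\alpha$ is locally bounded. We may therefore also require $|f_\alpha|\le j$ on $[r_1,r_2]$ for $\alpha\in Q$, and take $\chi$ equal to the identity on $[-j,j]$. Now \eqref{avg} holds for $(u_\alpha,f_\alpha)$ and all rational $A,B,\ell,I$. Take absolutely continuous parts. At a.e.\ $r$, choose $\ell$ and $I$ so that $\ell'(r)/\ell(r)$ approaches $A$. This gives \eqref{ric}.
\end{proof}

The next proposition is the only result of this section used later.

\begin{proposition}\label{weight}
Let $U=B_1(p)$. There are $0\le W\in L^1(U,\mu)$ and $t_0,c_0>0$ with the following property. If $B_t(x)\subset U$, $t\le t_0$, and $\theta\le\Lambda t^{-k}\mu(B_t(x))$ on at least half of $B_t(x)$ by measure, then
\[
 \int_{B_t(x)}W\,d\mu\ge c_0\Lambda^{-q}\zeta(x,t).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an estimate along a ray.} Fix $o$ and a ray as in Proposition~\ref{riccati}, and drop the index $\alpha$. Let $L=\min(L_\alpha,4)$, $0<r<L$ and $L'=\min(L,2r)$. On $[r/2,r]$ put $s(t)=L'-t$, and use \eqref{ric} with
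\[
A=\frac{1-\lambda}{2\lambda s},\qquad B=\frac{1-q-\lambda}{2\lambda s}.
\]
Multiply by $\lambda s$. Since the singular part of $u''$ is nonpositive, we get the inequality of measures
\[
 (u-qf+\lambda su')'\le b_k/s .
\]
Integrate from $r/2$ to $r$. By \eqref{concave}, $su'\ge-(N-1)$ at $r$ and $su'\le3(N-1)$ at $r/2$. Also $s(r/2)/s(r)\le2L/(L-r)$. Thus, for a.e.\ $r$,
\begin{equation}\label{rayest}
 \theta(\gamma(r))^{-q}h(r)\le C\Bigl(\frac L{L-r}\Bigr)^{b_k}\theta(\gamma(r/2))^{-q}h(r/2).
\end{equation}

\emph{Step 2: the function $W$.} For $o,y\in U$, let $L(o,y)$ be the supremum of the lengths of minimizing geodesics from $o$ through $y$, truncated at $4$. Put $\ext(o,y)=L(o,y)-d(o,y)$. Choose $c>0$ with $2^N\mu(B_2(p)\cap\{\theta<c\})\le\mu(U)/8$. Call $(o,y)$ \emph{good} if $\theta(\gamma_{oy}(\frac12))\ge c$. With $a=\kappa-qk$, define
\[
 W(y)=\theta(y)^{-q}\int_U\ext(o,y)^a\,\mathbf 1_{\{(o,y)\text{ good}\}}\,d\mu(o).
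\]
For fixed $o$, integrate in $y$ using polar coordinates. By \eqref{rayest}, \eqref{allk} and \eqref{concave}, the result is at most
\[
 Cc^{-q}\int\Bigl(\sup_{(0,L)}h_\alpha\Bigr)L^{b_k}\int_0^L(L-r)^{a-b_k}\,dr\,d\mathfrak q(\alpha)\le C'\mu(B_4(o)).
\]
Hence $W\in L^1(U)$.

\emph{Step 3: the lower bound.} Give $U\times B_t(x)$ its normalized product measure. By \eqref{mcp} with $y$ fixed, the pairs that are not good have measure at most $1/8$.

Put $\tau=4^{-N}/16$, and choose $t_0\le1$ so that $\mu(B_{4t_0}(x))\le\mu(U)/16$ for all $x\in U$. Let $d(o,x)\ge4t$, and consider a ray from $o$ that contains some $y\in B_t(x)$ with $\ext(o,y)<\tau t$. Its length $L$ is at least $3t$, and its last segment of length $t$ lies in $B_{2t}(x)$. Since $h(r)/r^{N-1}$ is nonincreasing,
$\int_{L-\tau t}^Lh\le2^N\tau\int_{L-t}^Lh$. Integrating over these rays gives
\[
 \mu\{y\in B_t(x):\ext(o,y)<\tau t\}\le2^N\tau\,\mu(B_{2t}(x))\le\mu(B_t(x))/16 .
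\]
Adding the points $o\in B_{4t}(x)$, we see that the pairs with $\ext<\tau t$ have measure at most $1/8$.

So at least a quarter of all pairs are good and satisfy both $\ext\ge\tau t$ and $\theta(y)\le\Lambda t^{-k}\mu(B_t(x))$. Therefore
\[
 \int_{B_t(x)}W\,d\mu\ge\tfrac14\mu(U)\,\tau^a\Lambda^{-q}\mu(B_t(x))^{1-q}t^{qk+a}.\qedhere
\]
\end{proof}

\section{Almost Euclidean balls}

\begin{lemma}\label{allard}
In the situation of \textup{(F2)(i)}, the measures $\pi_i=(u_i)_\#(\mu_i|_{B_{10}(p_i)})$ satisfy $|\pi_i-\mathcal L|(B_5(0))\to0$.
\end{lemma}

\begin{proof}
Let $E_i=(u_i)_\#((G(u_i)-I)\mu_i)$. Its total mass tends to zero. For $\psi\in C_c^\infty(B_9(0))$ and large $i$, harmonicity gives $\int\langle\nabla(\psi\circ u_i),\nabla u_i^b\rangle\,d\mu_i=0$. This says that $\nabla\pi_i=-\dv E_i$ on $B_9(0)$. Also $\pi_i\rightharpoonup\mathcal L$ there.

Take $\eta\in C_c^\infty(B_9(0);[0,1])$ equal to $1$ on $B_5(0)$, and put $w_i=\eta(\pi_i-\mathcal L)$. Then
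\[
 \nabla w_i=-\dv(\eta E_i)+v_i,\qquad v_i=E_i\nabla\eta+(\pi_i-\mathcal L)\nabla\eta .
\]
The measures $v_i$ have bounded mass, lie in a fixed compact set, and tend weakly to zero. Mollify at a scale tending to zero, chosen so small that the mass of $w_i$ drops by at most $1/i$. We may thus assume that all these objects are smooth.

If $\Gamma$ is the fundamental solution of the Laplacian on $\R^k$, then
\[
 w_i=-\sum_{a,b}\partial_a\partial_b\Gamma*(\eta E_i^{ab})+\sum_b\partial_b\Gamma*v_i^b .
\]
The first sum tends to zero in measure, by the Calder\'on--Zygmund weak $(1,1)$ inequality. The second tends to zero in $L^1_{\rm loc}$, as one sees by approximating $\nabla\Gamma\in L^1_{\rm loc}$ by continuous kernels. Hence $w_i\to0$ in measure. The $w_i$ are uniformly bounded below, because $\pi_i\ge0$, and they have uniformly bounded supports. Thus $\int w_i^-\to0$. Since also $\int w_i\to0$, we get $\int|w_i|\to0$.
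\end{proof}

\begin{lemma}\label{thick}
For $k\ge1$ there is $\Lambda=\Lambda(N,k)$ with the following property. Every normalized $\RCD(0,N)$ space $(X,p)$ of essential dimension $k$ that is sufficiently close to $\R^k$ has $\theta\le\Lambda$ on at least half of $B_1(p)$.
\end{lemma}

\begin{proof}
Otherwise there are such spaces $X_i\to\R^k$ with $\theta>i$ on at least half of $B_1(p_i)$. Take $u_i$ as in (F2)(i), with Lipschitz constant at most $A$, and let
\[
 \Sigma_i=\{z\in B_5(0):\liminf_{t\to0}t^{-k}\pi_i(B_t(z))\ge2\}.
\]
Differentiation of measures gives $\pi_i(\Sigma_i)\ge2\mathcal L(\Sigma_i)$. Hence $\pi_i(\Sigma_i)\le2|\pi_i-\mathcal L|(B_5(0))\to0$. On the other hand, $\pi_i(B_{At}(u_i(y)))\ge\mu_i(B_t(y))$ for $y\in B_1(p_i)$ and small $t$. So $u_i$ maps $B_1(p_i)\cap\{\theta>i\}$ into $\Sigma_i$ for large $i$, and $\pi_i(\Sigma_i)\ge\frac12$. This is a contradiction.
\end{proof}

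\section{Excluding concentration}\label{sec:conc}

Call a Radon measure $\nu$ on $X$ a \emph{Frostman measure} if $\nu(B_r(x))\le\zeta(x,r)$ for all $x\in X$ and $0<r\le1$.

\begin{proposition}\label{frostman}
Let $X$ be $\RCD(0,N)$ with $k=\dim X\le m$, and let $\nu\ne0$ be a Frostman measure on $X$. Then $\nu\ll\mu$, $k=m$ and $\kappa=qm$.
\end{proposition}

\begin{proof}
We use induction on $k$. A point carries no nonzero Frostman measure, because $\kappa>0$. So let $k\ge1$.

It suffices to prove that $\nu\ll\mu$. Indeed, in that case, at a.e.\ point,
\[
 \frac{d\nu}{d\mu}(x)\le\lim_{r\to0}\frac{r^\kappa}{\mu(B_r(x))^q}=\theta(x)^{-q}\lim_{r\to0}r^{\kappa-qk}.
\]
Since $\nu\neq0$, this forces $\kappa=qk$. As $\kappa\ge qm\geq qk$, we get $k=m$.

Suppose then that $\nu(E)>0$ for a compact $\mu$-null set $E\subset B_{1/2}(p)$. Let $\omega=W\mu$, with $W$ from Proposition~\ref{weight}. We claim that
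\begin{equation}\label{zerodens}
 \omega(B_r(x))/\zeta(x,r)\to0\quad\text{as }r\to0,\qquad\text{for $\nu$-a.e. }x\in E .
\end{equation}
Let $E_\eta\subset E$ be the set where the upper limit exceeds $\eta>0$, and let $O\supset E$ be open. The $5r$-covering lemma gives disjoint balls $B_{r_j}(x_j)\subset O$ with $r_j<1/5$ and $\omega(B_{r_j}(x_j))>\eta\zeta(x_j,r_j)$, whose fivefold enlargements cover $E_\eta$. Thus
\[
\nu(E_\eta)\le C\sum_j\zeta(x_j,r_j)\le C\omega(O)/\eta .
\]
Since $\omega(E)=0$, the claim follows. By Egorov's theorem we may shrink $E$ so that \eqref{zerodens} is uniform on $E$ and still $\nu(E)>0$. Replace $\nu$ by $\nu|_E$.

Put
\[
S_j=\sup\{\nu(B_r(x))/\zeta(x,r):x\in E,\ 0<r\le1/j\}\in(0,1].
\]
Choose $x_j\in E$ and $t_j\le1/j$ where the ratio is at least $S_j/2$. By doubling, $\nu(B_r(y))\le C_1S_j\zeta(y,r)$ for all $y\in X$ and $r\le t_j$. Consider the measures $\nu/(C_1S_j\zeta(x_j,t_j))$ on $X_{x_j,t_j}$. They are Frostman measures, and they give the unit ball mass at least $1/(2C_1)$. A subsequence converges to a nonzero Frostman measure on an $\RCD(0,N)$ space $(Y,y_0)$ with $\dim Y\le k$. By the induction hypothesis, $\dim Y=k$.

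Choose a regular point $y\in B_{1/2}(y_0)$ and points $y_j\to y$. For a fixed small $\rho>0$ and all large $j$, Lemma~\ref{thick} applies to $X_{y_j,\rho t_j}$. Proposition~\ref{weight} then gives
\[
 \omega(B_{t_j}(x_j))\ge\omega(B_{\rho t_j}(y_j))\ge c_0\Lambda^{-q}\zeta(y_j,\rho t_j)\ge c\,\zeta(x_j,t_j),
\]
with $c>0$ independent of $j$. This contradicts the uniform convergence in \eqref{zerodens}.
\end{proof}

\begin{proposition}\label{noconc}
Let $\varepsilon_i,\rho_i>0$ tend to zero. Let $(X_i,p_i)$ be normalized $\RCD(-\varepsilon_i,N)$ spaces with Radon measures $\nu_i$. Assume:
\begin{enumerate}
\item[(a)] $\nu_i(B_r(x))\le\zeta(x,r)$ for all $x\in X_i$ and $\rho_i\le r\le1$;
\item[(b)] $\nu_i(B_{5\rho_i}(x))\le\varepsilon_i\zeta(x,5\rho_i)$ for all $x\in X_i$;
\item[(c)] for any $x_i\in X_i$ and $t_i\in[\rho_i,1]$, every subsequential limit of $(X_i)_{x_i,t_i}$ has essential dimension at most $m$.
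\end{enumerate}
Then $\nu_i(B_1(p_i))\to0$.
\end{proposition}

\begin{proof}
Suppose that $\nu_i(B_1(p_i))\ge c>0$ along a subsequence.

\emph{Step 1: reduction to a Euclidean limit.} By (a) and (c), we may assume that $X_i\to X$ with $\dim X\le m$, and that $\nu_i$ converges weakly to a nonzero Frostman measure $\nu$. By Proposition~\ref{frostman}, $\dim X=m$, $\kappa=qm$ and $\nu=g\mu$. Choose a regular point $x$ that is a Lebesgue point of $g$ with $g(x)>0$. As $r\to0$,
\[
 X_{x,r}\to\R^m,\qquad \nu(B_r(x))/\zeta(x,r)\to g(x)\theta(x)^q>0 .
\]
Take $x_i\to x$, and let $r_i\to0$ sufficiently slowly. Replace $X_i$, $\nu_i$, $\rho_i$ by $(X_i)_{x_i,r_i}$, $\nu_i/\zeta(x_i,r_i)$, $\rho_i/r_i$. The hypotheses persist, as does a positive lower bound for $\nu_i(B_1(p_i))$. So we may assume that $X_i\to\R^m$.

\emph{Step 2: stopping radii.} Take $u_i$ from (F2)(i) and put $g_i=|G(u_i)-I|$. Choose positive $\eta_i\to0$ with $\int_{B_{10}(p_i)}g_i\,d\mu_i\le\eta_i^2$. For $x\in B_1(p_i)$ define
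\[
 r(x)=\sup\Bigl(\{\rho_i\}\cup\Bigl\{t\in[\rho_i,1]:\int_{B_t(x)}g_i\,d\mu_i>\eta_i\mu_i(B_t(x))\Bigr\}\Bigr).
\]
If $r(x)>\rho_i$, then
\begin{equation}\label{stop}
 \mu_i(B_{r(x)}(x))\le\eta_i^{-1}\int_{B_{r(x)}(x)}g_i\,d\mu_i\le\eta_i .
\end{equation}
By Bishop--Gromov comparison, $\sup_xr(x)\to0$. We claim that, for large $i$,
\begin{equation}\label{bilip}
 |u_i(x)-u_i(y)|\ge\tfrac12d(x,y)\quad\text{if }x\in B_1(p_i),\ y\in B_{10}(p_i),\ d(x,y)\ge r(x).
\end{equation}
Suppose that pairs $x_i,y_i$ violate this along a subsequence. Since $u_i$ converges to the identity, $t_i=d(x_i,y_i)\to0$. For each fixed $L>1$ and large $i$, the mean of $g_i$ on $B_{Lt_i}(x_i)$ is at most $\eta_i$, because $r(x_i)<Lt_i\le1$. By (F2)(ii) and (c), the maps $(u_i-u_i(x_i))/t_i$ on $(X_i)_{x_i,t_i}$ subconverge to an isometry onto $\R^m$. Then $|u_i(x_i)-u_i(y_i)|/t_i\to1$, a contradiction.

\emph{Step 3: covering.} Choose disjoint balls $B_a=B_{r_a}(x_a)$, with $x_a\in B_1(p_i)$ and $r_a=r(x_a)$, whose fivefold enlargements cover $B_1(p_i)$. By \eqref{bilip}, the Euclidean balls $D_a=B_{r_a/4}(u_i(x_a))\subset B_5(0)$ are disjoint, and $u_i^{-1}(D_a)\subset B_a$. Hence
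\[
\sum_a\bigl(\mu_i(B_a)+r_a^m\bigr)\le C .
\]
Let $\sum'$ denote the sum over the indices with $r_a>\rho_i$. By \eqref{stop} and disjointness, $\sum'\mu_i(B_a)\le\eta_i$. By Lemma~\ref{allard},
\[
 \sum\nolimits'(r_a/4)^m=\sum\nolimits'\mathcal L(D_a)\le\sum\nolimits'\mu_i(B_a)+|\pi_i-\mathcal L|(B_5(0))\to0 .
\]
Finally, $\zeta(x_a,r_a)=\mu_i(B_a)^{1-q}(r_a^m)^q\le\mu_i(B_a)+r_a^m$. Use (b) when $r_a=\rho_i$, and (a) otherwise. We obtain
\[
 \nu_i(B_1(p_i))\le C\varepsilon_i\sum_a\bigl(\mu_i(B_a)+r_a^m\bigr)+C\sum\nolimits'\bigl(\mu_i(B_a)+r_a^m\bigr)\to0,
\]
which is a contradiction.
\end{proof}

\section{Proofs of the upper bounds}\label{sec:proofs}

\begin{theorem}\label{general}
Let $1\le m<N$, and let $\mathcal F$ be a family of pairs $(X,\delta)$ with $X$ an $\RCD(-\delta^2,N)$ space. Assume:
\begin{itemize}
\item[$(*)$] if $(X_i,\delta_i)\in\mathcal F$, $x_i\in X_i$, $r_i\to\infty$ and $\delta_ir_i\to0$, then every subsequential limit of $(X_i)_{x_i,r_i}$ has essential dimension at most $m$.
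\end{itemize}
For each admissible $(q,\kappa)$ there is $C$ such that, for all $(X,\delta)\in\mathcal F$, $p\in X$ and $R\ge1$,
\begin{equation}\label{moment}
 \int_{B_R(p)}\mu(B_1(x))^{-q}\,d\mu(x)\le Ce^{C\delta R}\mu(B_R(p))^{1-q}R^\kappa .
\end{equation}
If $q=1$, then also $\Cov(p,R)\le Ce^{C\delta R}R^\kappa$.
\end{theorem}

\begin{proof}
Let $\Phi$ be the measure $\mu(B_1(\cdot))^{-q}\mu$. Bishop--Gromov comparison gives
\begin{equation}\label{trivial}
 \Phi(B_r(x))\le Cr^N\zeta(x,r)\qquad(r\ge1,\ \delta r\le1).
\end{equation}
We first find $C_0\geq 1$ such that $\Phi(B_R(p))\le C_0\zeta(p,R)$ whenever $R\ge1$ and $\delta R\le1/C_0$. If there is none, then there are $(X_i,\delta_i)\in\mathcal F$ and $R_i\ge1$ with $\delta_iR_i\to0$ and
\[
 S_i:=\sup\{\Phi(B_r(x))/\zeta(x,r):x\in X_i,\ 1\le r\le R_i\}\to\infty .
\]
Each $S_i$ is finite by \eqref{trivial}. Choose $(p_i,r_i)$ where the ratio is at least $S_i/2$. By \eqref{trivial}, $r_i\ge cS_i^{1/N}$, so $\rho_i:=S_i^{1/(2N)}/r_i\to0$.

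Consider $\nu_i=\Phi/(S_i\zeta(p_i,r_i))$ on $(X_i)_{p_i,r_i}$. Hypothesis (a) of Proposition~\ref{noconc} holds by the definition of $S_i$. Hypothesis (b) follows from \eqref{trivial}, with $\varepsilon_i=CS_i^{-1/2}+\delta_i^2r_i^2$. Hypothesis (c) follows from $(*)$, since $\rho_ir_i\to\infty$. But $\nu_i(B_1(p_i))\ge\frac12$, which contradicts that proposition.

Now let $R\geq1$ and $R>R_0:=1/(C_0\delta)$. Cover $B_R(p)$ by at most $Ce^{C\delta R}$ balls $B'$ of radius $R_0$ centred in it. Each has $\mu(B')\le Ce^{C\delta R}\mu(B_R(p))$. Each also satisfies $\Phi(B')\le C\mu(B')^{1-q}R^\kappa$: use the estimate just proved if $R_0\ge1$, and doubling at scale $R_0$ if $R_0<1$. Summing gives \eqref{moment}.

For $q=1$, take a maximal $1$-separated set $\{x_j\}\subset B_R(p)$. The balls $B_1(x_j)$ cover $B_R(p)$. The balls $B_{1/2}(x_j)\subset B_{2R}(p)$ are disjoint, and
\[
\Phi(B_{1/2}(x_j))\ge\frac{\mu(B_{1/2}(x_j))}{\mu(B_{3/2}(x_j))}\ge ce^{-C\delta}.
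\]
Now apply \eqref{moment} at radius $2R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}\textup{(i)}]
We use Antonelli's Hodge obstruction \cite[Corollary 3.2]{Ant}, which provides $\varepsilon,C>0$ depending only on $n,m$ with the following property. Suppose $\Ric\ge-\varepsilon r^{-2}$ and $\mathcal C_{m+1}\ge1$. Suppose also that there is a pointed $\varepsilon r$-Gromov--Hausdorff approximation from $B_{r/\varepsilon}(x)$ to a ball of the same radius in $\R^{m+1}\times Y$, for some proper length space $Y$. Then $r\le C$.

Let $N=n$, and let $\mathcal F$ consist of all $(M,\delta)$ satisfying \eqref{hyp}. Suppose a limit in $(*)$ had essential dimension $k\ge m+1$. At a regular point its tangent space is $\R^{m+1}\times\R^{k-m-1}$. So for a fixed small $\rho>0$ and all large $i$, the obstruction applies with $r=\rho r_i$. This is impossible, since $r_i\to\infty$. Thus $(*)$ holds. Both statements now follow from Theorem~\ref{general} and \eqref{adm}. Note that $D(n,m)<m$ exactly when $(m-1)(n-1)<(m+1)^2$.
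\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \cite{LLNR,Pap}, there is $\varepsilon_m>0$ with the following property. If every $R$-ball in a proper metric space has $(m+1)$-dimensional Hausdorff content at most $\varepsilon_mR^{m+1}$, then $\UW_m\le R$.

Our hypothesis says that $D(n,m)<m+1$. Fix $s$ with $\max\{m,D(n,m)\}<s<m+1$. By Theorem~\ref{B}(i), every $R$-ball has content at most $CR^s$ when $R\ge1$ and $\delta R\le1$. Choose $R=R(n)\geq 1$ with $CR^s\le\varepsilon_mR^{m+1}$, and put $\delta(n)=1/R$. The statement for scalar curvature is the case $m=n-2$, after rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By (F1), the family of all $(X,\delta)$ with $\dim X\le k$ satisfies $(*)$ with $m=k$. It is invariant under rescaling. Let $s\ge k$ and $s>D(N,k)$. By Theorem~\ref{general}, a unit ball in $X$ is covered by $Ce^{C\delta}r^{-s}$ balls of radius $r$, for every $r\le1$. Both assertions follow.
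\end{proof}

\section{Sharpness: proof of Theorem \ref{B}(ii)}

Put $a=n-m\ge2$ and $b=m-1$. Since $D\ge m$, we have $b\ge1$. Let $\beta>0$ solve $b\beta(1+\beta)=a/4$. Then $D=b(1+\beta)$, and $D\ge m$ means that $b\beta\ge1$.

Let $\eta\in(0,\frac12)$ be a small constant depending only on $n$, and let $\tau>0$ be small. On $S^n$ consider
\[
 g=dr^2+\varphi^2g_{S^a}+\psi^2g_{S^b},\qquad0\le r\le\pi/2,
\]
where
\[
 w=\sin^2r+\tau,\qquad\varphi=\eta\,(\tau/w)^{1/4}\sin r,\qquad\psi=\bigl((1+\tau)/w\bigr)^{\beta/2}\cos r .
\]
This metric is smooth except for a conical singularity along $r=0$, which we remove below.

\smallskip\noindent\emph{Ricci curvature.}
The curvature operator is diagonal in the basis of coordinate two-planes. Put $S=\sin^2r/w\in[0,1]$ and $T=\cos^2r/w$. Then $\varphi'/\varphi=(1-S/2)\cot r$ and $\psi'/\psi=-(1+\beta T)\tan r$. The eigenvalues are
\begin{align*}
 K_{r\varphi}&=-\varphi''/\varphi=1-\tfrac12S+T\bigl(\tfrac32-\tfrac54S\bigr),\\
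 K_{r\psi}&=-\psi''/\psi=1-3\beta S+\beta T\bigl(1-(\beta+2)S\bigr),\\
 K_{\varphi\psi}&=-\varphi'\psi'/(\varphi\psi)=(1-\tfrac12S)(1+\beta T),\\
 K_{\psi\psi}&=(1-\psi'^2)/\psi^2\ge-(\beta-1)_+-2\beta S-\beta^2ST,\\
 K_{\varphi\varphi}&=(1-\varphi'^2)/\varphi^2\ge\bigl(2\eta^2\sqrt{\tau w}\bigr)^{-1}.
\end{align*}
The fourth line uses $w/(1+\tau)\ge\sin^2r$ and the inequality $x^\beta-x\ge-(\beta-1)_+(1-x)$ on $[0,1]$. The fifth uses $0\le\varphi'\le\eta$.

The Ricci curvature tangent to $S^a$ is a sum of positive terms. The right sides of the first four lines decrease in $S$ for fixed $T$, so we may bound them below by setting $S=1$. For a unit vector $e$ tangent to $S^b$, and using $a=4b\beta(1+\beta)$, we find
\begin{align*}
 \Ric(\partial_r,\partial_r)&=aK_{r\varphi}+bK_{r\psi}\ge b(1-\beta+2\beta^2)>0,\\
 \Ric(e,e)&=K_{r\psi}+aK_{\varphi\psi}+(b-1)K_{\psi\psi}
 \ge1-\beta+2\beta^2+\beta T\bigl(b\beta(1+2\beta)-1\bigr)>0 .
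\end{align*}

\smallskip\noindent\emph{Intermediate curvature.}
For an $(m+1)$-plane $V$, the number $\mathcal C_{m+1}(V)$ is the trace of the curvature operator over the orthogonal complement of $\Lambda^2V^\perp$. It is therefore a combination of the eigenvalues with coefficients in $[0,1]$. Since $\dim V^\perp=a-1$, the total coefficient of $K_{\varphi\varphi}$ is at least $\binom a2-\binom{a-1}2\ge1$. All eigenvalues are at least $-C(n)/w$, and $\tau\le w\le2$. So, for $\eta$ small,
\[
 \mathcal C_{m+1}\ge K_{\varphi\varphi}-C(n)/w\ge2\tau^{-1/2}.
\]

\smallskip\noindent\emph{Smoothing.}
Choose $0<r_0<\tau$ so that $K_{r\psi},K_{\psi\psi}>0$ on $[0,r_0]$. This is possible because both are positive at $r=0$. Let $\chi$ be a cutoff equal to $1$ on $[0,r_0]$ and to $0$ beyond $2r_0$. Replace $\varphi$ by
\[
 \tilde\varphi=\varphi+(1-\eta)\,t\tanh(r/t)\,\chi(r).
\]
This function is odd near $0$ with $\tilde\varphi'(0)=1$, so the new metric is smooth. On $[0,r_0]$ the function $\tilde\varphi$ is increasing and concave, so all eigenvalues are nonnegative there. For small $t$ we also have, on this interval,
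\[
 K_{\tilde\varphi\tilde\varphi}\ge\frac{1-\tilde\varphi'}{r^2}\ge\frac{\tanh^2(r/t)}{2r^2}\ge\frac1{4r_0^2}\ge\tau^{-1/2}.
\]
On $[r_0,2r_0]$, $\tilde\varphi\to\varphi$ smoothly as $t\to0$. So for small $t$ the new metric $\tilde g$ has $\Ric\ge0$ and $\mathcal C_{m+1}\ge\varepsilon^{-2}$, where $\varepsilon=\tau^{1/4}$. Every point is within $\pi/2$ of $\{r=\pi/2\}$, which is a round sphere of radius at most $1$. Hence the diameter is at most $2\pi$.

\smallskip\noindent\emph{Counting balls.}
On $\Omega=\{4\varepsilon\le r\le1\}$ consider the measure $r^{-b\beta}\,dr\,d\mathrm{vol}_{S^a}\,d\mathrm{vol}_{S^b}$. Suppose an $\varepsilon$-ball meets $\Omega$ at a point with coordinate $r$. Within distance $2\varepsilon$ of that point, $\psi$ is comparable to $r^{-\beta}$. So the ball projects into a ball of radius $C\varepsilon r^\beta$ in $S^b$, and its measure is at most $C\varepsilon^{1+b}=C\varepsilon^m$. Covering $\Omega$ therefore requires at least
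\[
 c\,\varepsilon^{-m}\int_{4\varepsilon}^1r^{-b\beta}\,dr
\]
balls of radius $\varepsilon$. This is at least $c'\varepsilon^{-D}$ if $b\beta>1$, and at least $c'\varepsilon^{-m}\log(1/\varepsilon)$ if $b\beta=1$. The metrics $\varepsilon^{-2}\tilde g$, with $R=7/\varepsilon$ and $\varepsilon\to0$, prove the assertion.\qed

\end{document}
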